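# The Adiabatic Limit of $G_2$- and $\mathrm{Spin}(7)$-Instantons with Hyperkähler Fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson and Thomas proposed that instantons on a product $Y\times X$, with $X$ a small hyperkähler $4$-manifold, are described by Fueter maps from $Y$ to the moduli space of anti-self-dual connections on $X$. We prove that near every smooth Fueter map, obstructed or not, the moduli space of $G_2$- or $\mathrm{Spin}(7)$-instantons is cut out by a small perturbation of the Kuranishi map of the Fueter equation. In the $G_2$ case, when the fibre moduli space is compact, we prove the converse: every sequence of instantons subconverges smoothly to a Fueter map away from a rectifiable $1$-dimensional set, along which the lost energy is quantized by homology classes of $X$. As an application, we construct $G_2$-instantons on $T^3\times K3$ that do not reduce to lower dimensions.

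## 1. Introduction

### 1.1 Background

Along with their proposal for gauge theory on manifolds of special holonomy, Donaldson–Thomas [DT98] suggested a way to find its solutions. If one factor of a product $Y\times X$ is a small hyperkähler $4$-manifold, an instanton should restrict to an almost anti-self-dual (ASD) connection on each fibre. The resulting map from $Y$ to the ASD moduli space should then satisfy the Fueter equation, a quaternionic Cauchy–Riemann equation. The prototype is the theorem of Dostoglou–Salamon [DoS94] relating instantons to holomorphic curves.

The limiting equation has been analyzed by Haydys [H12], Salamon [S13] and Li [L19]; see also Kawai–Pacini [KP26]. Its relation to actual instantons is much less understood. Chen [C99] studied the convergence of the fibre components over a product of Calabi–Yau surfaces, without a converse. Walpuski [W17a, W17b] glued instantons from unobstructed Fueter sections in the related situation where the fibre is $\mathbb R^4$.

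Galt–Ma [GM24] introduced the $\alpha$-charge of a bundle over a product and determined the moduli space when it vanishes. The instantons are then pulled back from the fibre, up to a flat twist, and correspond to constant Fueter maps. They left open the case of positive $\alpha$-charge, and asked whether instantons can be reconstructed from their adiabatic limits when the charge is small.

In this paper we answer that question for small hyperkähler fibres. We also prove a compactness theorem which describes how a sequence of $G_2$-instantons can fail to arise from this reconstruction.

### 1.2 Main Results

Let $(X,\omega_1,\omega_2,\omega_3)$ be a closed hyperkähler $4$-manifold. The base $Y$ is either a closed hyperkähler $4$-manifold $(Y,\tau_1,\tau_2,\tau_3)$ or a flat $3$-torus. For $\epsilon>0$ the product carries the torsion-free structure
$$
\Phi_\epsilon=\mathrm{vol}_Y-\epsilon^2\sum_a\tau_a\wedge\omega_a+\epsilon^4\mathrm{vol}_X
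\qquad\text{or}\qquad
\varphi_\epsilon=\mathrm{vol}_Y-\epsilon^2\sum_a dy_a\wedge\omega_a ,
$$
with metric $g_\epsilon=g_Y+\epsilon^2g_X$.

We use the structure group $PU(r)$; passing to $SU(r)$ only adds the finite twists described in [GM24]. For a bundle $P\to Y\times X$, let $\mathcal M_\epsilon(P)$ be the moduli space of instantons, and put $\kappa(P)=c_2(\mathfrak g_P\otimes\mathbb C)/2r$.

Let $P_X$ be the restriction of $P$ to a fibre. Let $\mathcal N$ be the moduli space of ASD connections on $P_X$ that are irreducible, meaning that their stabilizer is trivial. It is a hyperkähler manifold, with complex structures $I_1,I_2,I_3$. A map $u:Y\to\mathcal N$ pulls back the universal connection to a connection $A_u$ on a bundle $P_u\to Y\times X$. For $Y=T^3$, we call $u$ a *Fueter map* if
$$
I_1\partial_1u+I_2\partial_2u+I_3\partial_3u=0 .
$$
The $4$-dimensional version is recalled in Section 2. Our first result places no restriction on the bundle and requires no transversality.

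**Theorem 1.1.** *Let $u:Y\to\mathcal N$ be a smooth Fueter map, and let $K$ and $K'$ be the kernel and cokernel of the linearized Fueter operator. There are a ball $\mathfrak B\subset K$ about the origin, a constant $\epsilon_0>0$, and real-analytic maps $\mathfrak o_\epsilon:\mathfrak B\to K'$ for $0\le\epsilon\le\epsilon_0$, with the following properties.*

*(a) The map $\mathfrak o_0$ is a Kuranishi map for the Fueter equation at $u$, and $\|\mathfrak o_\epsilon-\mathfrak o_0\|_{C^l}\le C_l\,\epsilon^2$ for every $l$.*

*(b) For $\epsilon>0$ there is a homeomorphism $\Theta_\epsilon$ from $\mathfrak o_\epsilon^{-1}(0)$ onto an open subset of $\mathcal M_\epsilon(P_u)$.*

*(c) Let $A_i$ be instantons on $P_u$ with parameters $\epsilon_i\to0$ and curvature bounded with respect to $g_1$. If their restrictions to the fibres converge uniformly to $u$, then $[A_i]$ lies in the image of $\Theta_{\epsilon_i}$ for large $i$.*

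Thus, if $K'=0$, the two moduli spaces are locally homeomorphic. On $T^3$ this never happens for a nonconstant map, because of translations. There we call $u$ *nondegenerate* if $K$ is spanned by $\partial_1u,\partial_2u,\partial_3u$.

**Corollary 1.2.** *Let $u:T^3\to\mathcal N$ be a nondegenerate Fueter map. For small $\epsilon$ there is a translation orbit of $G_2$-instantons at distance $O(\epsilon^2)$ from the orbit of $A_u$. It is a connected component of $\mathcal M_\epsilon(P_u)$, and it contains the image of $\Theta_\epsilon$.*

For the converse we take $Y=T^3$ and put
$$
\kappa_\alpha(P)=\big\langle\kappa(P)\smile[\alpha],[Y\times X]\big\rangle,\qquad \alpha=-\sum_a dy_a\wedge\omega_a .
$$
The $\alpha$-charge of [GM24] for the structure $\varphi_\epsilon$ is $\epsilon^2\kappa_\alpha(P)$. For $\beta\in H_2(X;\mathbb R)$, write $\omega(\beta)=(\langle\omega_a,\beta\rangle)_a\in\mathbb R^3$. We impose the following condition, which makes $\mathcal N$ compact.

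**(C)** *Every ASD connection on $X$ with the same obstruction class in $H^2(X;\mathbb Z/r)$ as $P_X$, and with charge at most $\kappa(P_X)$, is irreducible and has charge $\kappa(P_X)$.*

This is the analogue of the hypothesis in [DoS94]. Examples on $K3$ surfaces are given in Section 6.

**Theorem 1.3.** *Let $Y=T^3$, assume (C), and let $A_i$ be $G_2$-instantons on $P$ with parameters $\epsilon_i\to0$. After passing to a subsequence, there are a closed $1$-rectifiable set $S\subset Y$ of finite length and a smooth Fueter map $u:Y\setminus S\to\mathcal N$ such that:*

*(a) Up to gauge, $A_i\to A_u$ smoothly on compact subsets of $(Y\setminus S)\times X$.*

*(b) Up to a set of length zero, $S$ is a finite disjoint union of sets $S_\beta$, with $\beta\in\frac1{2r}H_2(X;\mathbb Z)$, and $S_\beta$ is almost everywhere tangent to $\omega(\beta)$.*

*(c) The energy identity*
$$
\kappa_\alpha(P)=\int_Y|du|^2+\sum_\beta|\omega(\beta)|\;\mathcal H^1(S_\beta)
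$$
*holds. Orient $S_\beta$ by $\omega(\beta)$. Then the current $\sum_\beta[S_\beta]\otimes\beta$ has no boundary in any open set over which $u$ extends smoothly.*

*If $S=\varnothing$, then $A_i$ is given by Theorem 1.1 for large $i$.*

The weighted set in (b) is a gauge-theoretic counterpart of the gradient cycles of Donaldson–Scaduto [DSc20].

The two theorems also produce instantons that are not accessible through complex geometry. On $T^3\times K3$, an instanton that comes from the fibre, or from a Hermitian Yang–Mills connection on $T^2\times K3$, satisfies $\iota_vF_A=0$ for some constant vector field $v\neq0$.

**Theorem 1.4.** *There is a hyperkähler $K3$ surface $X$ with the following property. For all small $\epsilon$, there are a flat structure on $T^3$ and an irreducible $SO(3)$ instanton $A$ on $(T^3\times X,\varphi_\epsilon)$ with $\iota_vF_A\neq0$ for every constant vector field $v\neq0$.*

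The proofs work in the fixed metric $g_1$. We show that a bound on the curvature in this metric implies bounds on all its derivatives, although the equation degenerates as $\epsilon\to0$. We also find norms in which the linearized equation is uniformly invertible while its quadratic terms stay bounded. The differential inequality of Section 3.2 is modelled on [DoS94]. The analysis of $S$ follows the scheme of Lin [Lin99] and Tian [T00], which was applied to Fueter maps in [W17c, BT19]; see also [R26].

Two limitations should be stated. First, Theorem 1.3 does not treat fibres that degenerate to ideal or reducible connections. Second, its proof uses a monotonicity formula special to a $3$-dimensional base. In the $\mathrm{Spin}(7)$ case we obtain compactness only under a curvature bound (Proposition 3.1).

## 2. Adiabatic Instantons

In this section we write the instanton equation in components, identify its limit with the Fueter equation, and derive the monotonicity formula.

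Norms and adjoints refer to $g_1$ unless stated otherwise. The symbol $*$ denotes a bilinear contraction with parallel coefficients, and $c(A)$ is the Chern–Weil form of $\kappa(P)$. We normalize the metric on $\mathfrak g_P$ so that $c(A)=(|F_A^-|^2-|F_A^+|^2)\,\mathrm{vol}$ on a $4$-manifold.

### 2.1 The Equations

Decompose the curvature by type, writing
$$
F_A=G+\Psi+V\in\Omega^{2,0}\oplus\Omega^{1,1}\oplus\Omega^{0,2}.
$$
For $\Phi_\epsilon$, the bundle $\Lambda^2_7$ is spanned by the forms $\tau_a-\epsilon^2\omega_a$ and by a rank-$4$ subbundle of $\Lambda^{1,1}$ that does not depend on $\epsilon$. Let $\sigma$ be the projection onto this subbundle, and identify $\tau_a$ with $\omega_a$. The instanton equation becomes
$$
\sigma(\Psi)=0,\qquad V^+=\epsilon^2G^+. \tag{2.1}
$$

We regard the $G_2$ case as the circle-invariant case over $S^1\times T^3$. An invariant connection is a pair $(A,\xi)$ with $\xi\in\Omega^0(\mathfrak g_P)$, and (2.1) reads
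$$
\star(F_A\wedge\psi_\epsilon)+d_A\xi=0,\qquad\psi_\epsilon=\star\varphi_\epsilon .
$$
On a closed manifold the Bianchi identity forces $d_A\xi=0$, so $\xi=0$ when $A$ is irreducible. For $\xi=0$ the first equation in (2.1) is $\sum_aI_a\Psi_a=0$. Here $\Psi_a=\iota_{\partial_a}\Psi$, and $I_a=\star_X(\,\cdot\wedge\omega_a)$ acts on $1$-forms.

On a $\mathrm{Spin}(7)$-manifold the half-spinor bundles are $\Lambda^1$ and $\Lambda^0\oplus\Lambda^2_7$. The linearized equation together with the Coulomb condition is the twisted Dirac operator. For $g_\epsilon$ this operator is $D_Y+\epsilon^{-1}D_X$, where $D_YD_X+D_XD_Y$ is Clifford multiplication by $\Psi$.

We split $\mathfrak g_P$-valued spinors by their chirality along $X$, and write $a$ for the negative part and $c$ for the positive part. For a $1$-form, $a\in\Omega^{0,1}$ and $c\in\Omega^{1,0}$. Up to normalization $D_Xa=(d_X^*a,d_X^+a)$, and
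$$
D_X^2a=\nabla_X^*\nabla_Xa+V^-*a,\qquad D_X^2c=\nabla_X^*\nabla_Xc+V^+*c. \tag{2.2}
$$

### 2.2 Fueter Maps

On an irreducible ASD fibre, (2.2) shows that $D_X$ is injective on positive spinors. Hence $\mathcal N$ is smooth, and its tangent space is the kernel of $D_X$ on $1$-forms. The universal connection on $\mathcal N\times X$ is defined by the Coulomb slices [DK90, Chapter 5], so that $\Psi(A_u)=du$. We call $u$ a *Fueter map* if $\sigma(du)=0$.

The following observation is well known [DT98, H12, L19].

**Lemma 2.1.** *Up to gauge, the solutions of (2.1) with $\epsilon=0$ and irreducible fibres are exactly the connections $A_u$ with $u$ a Fueter map.*

*Proof.* The fibres of a solution $A$ are ASD, so they define a map $u$. Since the stabilizers are trivial, $A=A_u+c$ for a unique $c\in\Omega^{1,0}$. Then $\sigma(\Psi)$ is the sum of $\sigma(du)\in\ker D_X$ and a nonzero multiple of $D_Xc$. These two terms are orthogonal on each fibre. So $\sigma(\Psi)=0$ if and only if $\sigma(du)=0$ and $c=0$. ∎

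### 2.3 Energy and Monotonicity

Let $A$ be a $G_2$-instanton over an open subset of $T^3$, and put
$$
e(y)=\int_{X_y}|\Psi|^2+2\epsilon^2|G|^2 .
$$
For a closed $2$-form $\eta$ on $X$, the fibre integral $j(\eta)=\int_Xc(A)\wedge\eta$ is a closed $2$-form on the base. Define a matrix-valued function $Q$ by $Q_{ab}\,\mathrm{vol}_Y=-dy_a\wedge j(\omega_b)$.

**Lemma 2.2.** *We have $\operatorname{tr}Q=e$, and $\sum R_{ab}Q_{ab}\le e$ for every $R\in SO(3)$. Consequently $\int_Ye=\kappa_\alpha(P)$, and $s^{-1}\int_{B_s(y)}e$ is nondecreasing in $s$.*

*Proof.* For an instanton,
$$
c(A)\wedge\varphi_\epsilon=(\epsilon^4|G|^2+\epsilon^2|\Psi|^2+|V|^2)\,\mathrm{vol}.
$$
Subtract $c(A)\wedge\mathrm{vol}_Y=(|V^-|^2-|V^+|^2)\,\mathrm{vol}$, and use $2|V^+|^2=\epsilon^4|G|^2$. This gives $\operatorname{tr}Q=e$.

Rotating the triple $\omega_b$ by $R$ gives another $G_2$-structure $\varphi^R_\epsilon$ with the same metric. For every connection, $c(A)\wedge\varphi_\epsilon^R$ is at most the energy density. This is the stated inequality.

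Taking $R=2n\otimes n-1$ for a unit vector $n$ gives $Q(n,n)\le e$. Since $j(\omega_b)$ is closed, Stokes' theorem yields
$$
\int_{B_s}e=s\int_{\partial B_s}Q(n,n)\le s\int_{\partial B_s}e ,
$$
with $n$ the unit normal. This is the monotonicity. ∎

## 3. Curvature Estimates

This section contains the a priori estimates. We first show that bounded curvature implies smooth compactness. We then obtain the curvature bound from small energy.

Put $\square_\epsilon=\epsilon^2\nabla_Y^*\nabla_Y+\nabla_X^*\nabla_X$. An instanton is a Yang–Mills connection for the Ricci-flat product metric $g_\epsilon$. The mixed and horizontal components of its Weitzenböck formula are
$$
\nabla_Y^*\nabla_Y\Psi+\epsilon^{-2}D_X^2\Psi=G*\Psi, \tag{3.1}
$$
$$
\square_\epsilon G=\Psi*\Psi+\epsilon^2\,G*G+\epsilon^2\,\mathrm{Rm}_Y*G. \tag{3.2}
$$
In (3.1) the term $V^-*\Psi$ is part of $D_X^2\Psi$, and we have replaced $\epsilon^{-2}V^+$ by $G^+$.

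The Bianchi identity gives $d_A(\Psi+V)=-d_XG$. The Yang–Mills equation gives
$$
d_X^*\Psi=-\epsilon^2d_Y^*G,\qquad d_Y^*\Psi=-\epsilon^{-2}d_X^*V=-2d_X^*G^+ .
$$
Hence, in the metric $g_1$,
$$
(d_A+d_A^*)(\Psi+V)\ \text{ is a linear expression in }\nabla_XG\text{ and }\epsilon^2\nabla_YG, \tag{3.3}
$$
with parallel coefficients bounded uniformly in $\epsilon$.

### 3.1 Higher Derivatives

The next result holds in both the $G_2$ and the $\mathrm{Spin}(7)$ case.

**Proposition 3.1.** *Let $U\subset Y$ be open, and let $A_i$ be instantons over $U\times X$ with parameters $\epsilon_i\to0$. Suppose that $|V|+|\Psi|+\epsilon_i|G|\le\Lambda$, and that on every fibre*
$$
\|\xi\|_{L^2(X)}\le\Lambda\|\nabla_X\xi\|_{L^2(X)}\qquad\text{for all }\xi\in\Omega^0(X,\mathfrak g_P). \tag{3.4}
$$
*Then all covariant derivatives of $F_{A_i}$ are bounded on compact subsets, uniformly in $i$. Up to gauge, a subsequence converges smoothly on compact subsets to a solution of (2.1) with $\epsilon=0$.*

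*Proof.* We use two interior estimates for a $\mathfrak g_P$-valued tensor $T$. Let $2\le p<\infty$, and write $h(y)=\|T\|_{L^2(X_y)}$. The norms on the left below are taken over a smaller domain than those on the right.

After dilating $Y$ by $\epsilon^{-1}$, the operator $\square_\epsilon$ becomes the Laplacian of a connection with bounded curvature. Summing the usual $L^p$ estimates over unit balls gives
$$
\|T\|_p+\|\nabla_XT\|_p+\epsilon\|\nabla_YT\|_p\le C\big(\|\square_\epsilon T\|_p+\|h\|_p\big). \tag{3.5}
$$

Now suppose that $T$ has only $Y$-indices. Kato's inequality and (3.4) give
$$
\epsilon^2\Delta h\ge\Lambda^{-2}h-\|\square_\epsilon T\|_{L^2(X_y)}, \tag{3.6}
$$
where $\Delta=-d^*d$ on $Y$. Test this against $\zeta^ph^{p-1}$ for a cutoff function $\zeta$. The cutoff error is at most $C\int(\zeta h)^{p-2}(\epsilon h)^2$, so
$$
\|h\|_p\le C\big(\|\square_\epsilon T\|_p+\epsilon\|T\|_p\big). \tag{3.7}
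$$

Call a quantity *controlled* if it is bounded in $L^p_{\rm loc}$ for every finite $p$, uniformly in $i$. Products of controlled quantities are controlled. The right side of (3.2) is bounded, and so is $\epsilon G$. By (3.7) and (3.5), $G$ is controlled, and hence so is $F$. Assume inductively that $\nabla^jF$ is controlled for $j\le k$.

***Step 1.*** Differentiate (3.2) $k$ times. All the terms of $\square_\epsilon\nabla^kG$, including the commutators, involve at most $k$ derivatives of $F$. By (3.5), the quantities $\nabla_X\nabla^kG$ and $\epsilon\nabla_Y\nabla^kG$ are controlled.

***Step 2.*** Since $F$ is controlled, there are local Coulomb gauges for $g_1$ [U82]. The elliptic estimate for (3.3), differentiated $k$ times, together with Step 1, controls $\nabla^{k+1}(\Psi+V)$.

***Step 3.*** Differentiate (3.2) $k+1$ times along $Y$. Every top-order term of $\square_\epsilon\nabla_Y^{k+1}G$ contains $\nabla^{k+1}\Psi$, or $\nabla_X\nabla^kG$, or $\epsilon^2\nabla^{k+1}G$. These are controlled by Steps 1 and 2, and so is $\epsilon\nabla_Y^{k+1}G$. Now (3.7) and (3.5) control $\nabla_Y^{k+1}G$.

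This completes the induction. The Sobolev inequality gives pointwise bounds, and Uhlenbeck's theorem gives the convergent subsequence. ∎

### 3.2 Small Energy

In this subsection $Y=T^3$ and (C) holds. We begin at the scale of the fibre.

**Lemma 3.2.** *For each $\eta>0$ there is $\delta>0$ with the following property. Suppose $\epsilon^{-1}\int_{B_{4\epsilon}(y)}e\le\delta$, and dilate the base by $\epsilon^{-1}$. Then over $B_2\times X$ the instanton is $\eta$-close in $C^2$, up to gauge, to the pull-back of a point of $\mathcal N$.*

*Proof.* After dilation we have $\epsilon=1$, and the total energy on the fibre over $y$ is $\kappa(P_X)+e(y)$. Consider a sequence of instantons with $\int_{B_4}e\to0$.

For a test function $f$, apply Stokes' theorem to $c(A)\wedge f\,\iota_{\partial_a}\mathrm{vol}_Y$. This gives
$$
\int\partial_af\;c(A)\wedge\mathrm{vol}_Y=O\big(\|\Psi\|_{L^2}\|V\|_{L^2}\big)\to0 .
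$$
So the energy measures subconverge to a product $\mathrm{vol}_Y\otimes m$, where $m(X)=\kappa(P_X)$.

By small-energy regularity [N88], the connections subconverge smoothly away from $B_4\times\Sigma$, where $\Sigma$ is a finite set of atoms of $m$. The limit has $\Psi=G=V^+=0$. It is therefore the pull-back of a finite-energy ASD connection on $X\setminus\Sigma$.

This connection extends over $\Sigma$ by Uhlenbeck's removable singularity theorem. It has the same obstruction class as $P_X$, and its charge is at most $\kappa(P_X)-m(\Sigma)$. By (C) we have $\Sigma=\varnothing$, and the limit lies in $\mathcal N$. ∎

Fix $\eta$ small. Wherever Lemma 3.2 applies, compactness of $\mathcal N$ gives the uniform fibre estimates
$$
\|G\|_{L^4}\le C\|\nabla_XG\|_{L^2},\qquad\|\Psi\|_{L^4}\le C\big(\|\Psi\|_{L^2}+\|D_X\Psi\|_{L^2}\big), \tag{3.8}
$$
as well as (3.4). Moreover $V$ is bounded, and $\epsilon|\Psi|+\epsilon^2|G|\le C\eta$. In the dilated picture the $1$-forms $\iota_{\partial_a}F$ solve the linear equation $\nabla^*\nabla b=F*b$. Therefore
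$$
\sup_{X_y}\big(|\Psi|^2+\epsilon^2|G|^2\big)\le C\epsilon^{-3}\int_{B_\epsilon(y)}e. \tag{3.9}
$$

**Proposition 3.3.** *There is $\delta_0>0$ such that, if $s\ge100\epsilon$ and $s^{-1}\int_{B_s(y)}e\le\delta_0$, then (3.4) holds over $B_{s/8}(y)$ and*
$$
|V|\le C,\qquad|\Psi|^2+\epsilon^2|G|^2\le Cs^{-3}\int_{B_s(y)}e\qquad\text{on }B_{s/8}(y)\times X .
$$

*Proof.* By Lemma 2.2, every ball of radius $\rho\le s/2$ centred in $B_{s/2}(y)$ satisfies $\rho^{-1}\int_{B_\rho}e\le2\delta_0$. So Lemma 3.2 applies throughout $B_{s/2}(y)$.

With all norms taken on the fibre, (3.1) and (3.2) give
$$
\tfrac12\Delta e\ge\epsilon^{-2}\|D_X\Psi\|_2^2+2\|\nabla_XG\|_2^2-C\int_X\big(|G||\Psi|^2+\epsilon^2|G|^3\big).
$$
By (3.8), the last term is bounded by
$$
C\|\nabla_XG\|_2\,\|\Psi\|_2\big(\|\Psi\|_2+\|D_X\Psi\|_2\big)+C\epsilon^2\|G\|_2\,\|\nabla_XG\|_2^2 .
$$
Since $\epsilon\|\Psi\|_2$ and $\epsilon^2\|G\|_2$ are small, the derivative terms can be absorbed. We obtain $\Delta e\ge-Ce^2$.

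Heinz's point-picking argument applies to this inequality, because $\rho^{-1}\int_{B_\rho}e$ is small at every scale. It gives $e\le Cs^{-3}\int_{B_s}e$ on $B_{s/4}(y)$. The pointwise bound follows from (3.9). ∎

## 4. Reconstruction of Instantons

In this section we prove Theorem 1.1 and Corollary 1.2. Fix a smooth Fueter map $u$. All operators are coupled to $A_u$, and $\|\cdot\|_k$ is the $L^2_k$ norm on $Y\times X$. In the $G_2$ case all sections are circle-invariant. The inequality (3.4) holds for $A_u$, since $u(Y)$ is compact.

### 4.1 The Linear Theory

Consider the formally self-adjoint operator
$$
L_\epsilon(a,c)=\big(D_Ya+D_Xc,\ D_Xa+\epsilon^2D_Yc\big)
$$
on spinors of both total chiralities. Its restriction to $1$-forms is the linearization of (2.1), together with the Coulomb condition for $g_\epsilon$. The other half is the adjoint of this restriction. We use the norm
$$
|\!|\!|(a,c)|\!|\!|_k=\|a\|_{k+1}+\|c\|_k+\|\nabla_Xc\|_k+\epsilon\|c\|_{k+1}.
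$$

**Lemma 4.1.** *For small $\epsilon\ge0$, a solution of $L_\epsilon(a,c)=(f_1,f_2)$ satisfies*
$$
|\!|\!|(a,c)|\!|\!|_k\le C_k\big(\|f_1\|_k+\|f_2\|_{k+1}+\|a\|_0\big).
$$

*Proof.* ***Step 1 ($k=0$).*** The fibre operator $D_X^2$ is invertible on positive spinors. Replace $a$ by $a-D_X(D_X^2)^{-1}f_2$. This changes $a$ by $O(\|f_2\|_1)$ in $L^2_1$, changes $f_1$ by $O(\|f_2\|_1)$ in $L^2$, and reduces us to $f_2=0$.

Now expand $\|f_1\|^2+\epsilon^{-2}\|f_2\|^2$ in $L^2$. We get
$$
\|f_1\|^2=\|D_Ya\|^2+\|D_Xc\|^2+\epsilon^{-2}\|D_Xa\|^2+\epsilon^2\|D_Yc\|^2+2\big\langle(D_YD_X+D_XD_Y)a,\,c\big\rangle .
$$
When $\epsilon=0$ we have $D_Xa=0$, and the same identity holds without the third term. The last term is $O(\|a\|\,\|c\|)$. Also $\|D_Xc\|=\|\nabla_Xc\|\ge\Lambda^{-1}\|c\|$. The Weitzenböck formulas for $D_X$ and $D_Y$ now give the estimate.

***Step 2 (horizontal derivatives).*** Apply Step 1 to $\nabla_Y^k(a,c)$, which carries only extra $Y$-indices. The commutators of $\nabla_Y$ with $D_X$ and $D_Y$ have order zero. So they contribute at most $C(\|a\|_k+\|c\|_{k-1})$ to the $L^2$ norm of the first component. They contribute at most $C(\|a\|_k+\epsilon^2\|c\|_k)$ to the $L^2_1$ norm of the second. Both quantities are bounded by induction on $k$.

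***Step 3 (vertical derivatives).*** Apply the elliptic estimate on the fibres to
$$
D_Xa=f_2-\epsilon^2D_Yc,\qquad D_Xc=f_1-D_Ya .
$$
Each application bounds a derivative of order $k+1$ by derivatives of the same order with one fewer $X$-index. Starting from Step 2, we obtain all the remaining terms. ∎

Let $\pi$ be the fibrewise projection onto $\ker D_X$. The operator $\pi D_Y\pi$ is a Dirac operator on $Y$. Its two halves are the linearized Fueter operator and its adjoint, so its kernel is $K\oplus K'$. Let $\Pi$ be the $L^2$ projection onto $K\oplus K'$.

**Proposition 4.2.** *Let $k\ge1$ and let $\epsilon\ge0$ be small. Given $(f_1,f_2)\in L^2_k\oplus L^2_{k+1}$ and $z\in K\oplus K'$, the system*
$$
L_\epsilon(a,c)=(f_1+h,\,f_2),\qquad\Pi a=z,\qquad h\in K\oplus K',
$$
*has a unique solution, and $|\!|\!|(a,c)|\!|\!|_k+|h|\le C_k\big(\|f_1\|_k+\|f_2\|_{k+1}+|z|\big)$.*

*Proof.* Suppose the estimate fails along a sequence $\epsilon_i\to0$. By Lemma 4.1 and Rellich's theorem, there is a limit with $(a,h)\neq0$ and
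$$
D_Xa=0,\qquad D_Ya+D_Xc=h,\qquad\Pi a=0 .
$$
Applying $\pi$ gives $\pi D_Y\pi a=h$. Since $h$ lies in the kernel of this self-adjoint operator, $h=0$. Then $a\in K\oplus K'$, so $a=0$, a contradiction.

For $\epsilon>0$ the system is a self-adjoint Fredholm problem. It is injective, hence invertible. For $\epsilon=0$, a solution is obtained as a weak limit of solutions with $\epsilon\to0$. ∎

### 4.2 Gauge Fixing

We say that $A_u+(a,c)$ is in *Coulomb gauge* if $d_X^*a+\epsilon^2d_Y^*c=0$.

**Lemma 4.3.** *Let $k\ge5$. If $\|(a,c)\|_{k+2}$ is small, then $A_u+(a,c)$ is gauge equivalent to a connection $A_u+(a',c')$ in Coulomb gauge with $\|(a',c')\|_{k+1}\le C\|(a,c)\|_{k+2}$. Two connections in Coulomb gauge that are $C^0$-close to $A_u$ and gauge equivalent are equal. All constants are independent of $\epsilon\in(0,1]$.*

*Proof.* Put $\|\xi\|_{l,\epsilon}=\|\xi\|_l+\|\nabla_X\xi\|_l+\epsilon\|\nabla_Y\xi\|_l$. We claim that
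$$
\square_\epsilon\xi=\nabla_X^*p+\epsilon\nabla_Y^*q+f\quad\Longrightarrow\quad\|\xi\|_{l,\epsilon}\le C_l\big(\|p\|_l+\|q\|_l+\|f\|_l\big).
$$
For $l=0$, integrate by parts and use (3.4). For the inductive step, apply the case $l=0$ to $\nabla_Y^l\xi$. The commutators have the same form as the right side, with data bounded by $\|\xi\|_{l-1,\epsilon}$. This bounds $\|\xi\|_l$. Differentiating $l$ times in arbitrary directions and integrating by parts then bounds the other two terms.

The Coulomb condition for $e^\xi\cdot(A_u+(a,c))$ has this form, with $f=0$ and
$$
p=a+O(\xi)*(a,\nabla_X\xi),\qquad q=\epsilon c+O(\xi)*(\epsilon c,\epsilon\nabla_Y\xi).
$$
Since $L^2_{k+2}$ is an algebra, the contraction mapping principle solves it in the norm $\|\xi\|_{k+2,\epsilon}$. This proves the first statement.

For the second, the gauge transformation is close to the identity on every fibre, because the stabilizers along $u(Y)$ are trivial. Write it as $e^\xi$. Pair the difference of the two Coulomb conditions with $\xi$. This bounds $\|\nabla_X\xi\|_0^2+\epsilon^2\|\nabla_Y\xi\|_0^2$ by a small multiple of $\|\xi\|_{0,\epsilon}^2$. By (3.4), $\xi=0$. ∎

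### 4.3 The Kuranishi Maps

*Proof of Theorem 1.1.* Fix $k\ge5$ and write $x=(a,c)$. The equations (2.1) for $A_u+x$, together with the Coulomb condition, take the form $\mathcal F_\epsilon(x)=0$, where
$$
\mathcal F_\epsilon(x)=\big(0,\,\epsilon^2f_0\big)+L_\epsilon x+\big(a*c,\ a*a+\epsilon^2c*c\big)
$$
and $f_0$ is a fixed multiple of $G^+(A_u)$. The last term is a quadratic map from the norm $|\!|\!|\cdot|\!|\!|_k$ to $L^2_k\oplus L^2_{k+1}$, bounded uniformly in $\epsilon$.

***Step 1 (Construction).*** By Proposition 4.2 and the contraction mapping principle, for small $z\in K$ and small $\epsilon\ge0$ the system
$$
\mathcal F_\epsilon(x)=(h,0),\qquad\Pi a=z,\qquad h\in K', \tag{4.1}
$$
has a unique solution in a ball whose radius is independent of $\epsilon$. Call it $(x_\epsilon(z),\mathfrak o_\epsilon(z))$. The equation is polynomial, so the solution extends holomorphically to a fixed complex ball in $K\otimes\mathbb C$.

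***Step 2 (The limit).*** For $\epsilon=0$, the second component of (4.1) says that the fibres are ASD and lie in the Coulomb slices through $u(y)$. So $a$ is a coordinate on the space of maps near $u$. As in Lemma 2.1, the first component determines $c$ and says that the Fueter operator lies in a finite-dimensional complement to the image of its linearization. Thus $\mathfrak o_0$ is a Kuranishi map for the Fueter equation.

Run Step 1 with $k+3$ in place of $k$, shrinking the ball. Then $x_0(z)$ is bounded in $L^2_{k+3}$, and so it solves (4.1) for $\epsilon>0$ with an error $O(\epsilon^2)$. The contraction estimate gives
$$
|\!|\!|x_\epsilon(z)-x_0(z)|\!|\!|_k+|\mathfrak o_\epsilon(z)-\mathfrak o_0(z)|\le C\epsilon^2
$$
on the complex ball. Cauchy's estimates now prove (a).

***Step 3 (The chart).*** For $\epsilon>0$ and $\mathfrak o_\epsilon(z)=0$, put $\Theta_\epsilon(z)=[A_u+x_\epsilon(z)]$. This is a smooth instanton, by elliptic regularity. The map $\Theta_\epsilon$ is injective by Lemma 4.3.

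The inequality at the end of the proof of that lemma also shows that the linearized gauge condition at $A_u+x_\epsilon(z)$ is invertible. So every nearby instanton has a nearby representative in Coulomb gauge, depending continuously on it. By uniqueness in (4.1), this representative is $A_u+x_\epsilon(\Pi a)$. This proves (b).

***Step 4 (Surjectivity).*** Let $A_i$ be as in (c), where convergence of the fibres is understood in the $L^2$ distance modulo gauge. The fibres have bounded curvature and irreducible limits, so (3.4) holds uniformly for large $i$.

By Proposition 3.1 and Lemma 2.1, $A_i\to A_u$ smoothly up to gauge. By Lemma 4.3 we may take $A_i=A_u+x_i$ in Coulomb gauge, with $|\!|\!|x_i|\!|\!|_k\to0$. Uniqueness in (4.1) proves (c). ∎

**Remark 4.4.** For $Y=T^3$, let the flat structure vary in a small neighbourhood of the given one, keeping $A_u$, $K$ and $K'$ fixed. The estimates above remain uniform. So $\mathfrak o_\epsilon$ depends continuously on the flat structure, and $\mathfrak o_\epsilon-\mathfrak o_0=O(\epsilon^2)$ uniformly.

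*Proof of Corollary 1.2.* On $T^3$ the linearized Fueter operator is self-adjoint, so $K'=K$. A solution of (4.1) is a pair $(A,\xi)$ with
$$
\star(F_A\wedge\psi_\epsilon)+d_A\xi=h ,
$$
where $h\in K$ is a fixed multiple of $\mathfrak o_\epsilon(z)$, regarded as a vertical $1$-form. We pair this equation with $\iota_{\partial_a}F_A$ in the $L^2$ product of $g_\epsilon$.

The first term gives a multiple of $\int c(A)\wedge\iota_{\partial_a}\psi_\epsilon$. This is $\epsilon^2$ times a characteristic number independent of $\epsilon$. That number vanishes, as the same computation for $A_u$ shows, because $A_u$ solves (2.1) with $\epsilon=0$.

The second term gives $\langle F_A,dy_a\wedge d_A\xi\rangle$. Write $F_A=3\pi_7F_A-\star(\varphi_\epsilon\wedge F_A)$. The last summand contributes zero, by Stokes' theorem and the Bianchi identity. The first contributes
$$
\lambda\langle h-d_A\xi,\ \partial_a\times d_A\xi\rangle=\lambda\langle h,\ \partial_a\times d_A\xi\rangle ,
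$$
where $\lambda$ is a universal constant and $\times$ is the cross product.

Hence $h$ is orthogonal to the vertical part of $\iota_{\partial_a}F_A-\lambda\,\partial_a\times d_A\xi$. This vertical part is $\partial_au+O(|z|+\epsilon^2)$. Since the $\partial_au$ span $K$, we get $h=0$ for small $z$ and $\epsilon$.

So the image of $\Theta_\epsilon$ is an open ball of dimension $\dim K$. Through each of its points the translation orbit has dimension at least $\dim K$, so each orbit meets the ball in an open set. The ball is connected, and therefore lies in a single orbit. That orbit is compact, connected and open. ∎

## 5. Compactness

We now prove Theorem 1.3. Throughout, $Y=T^3$ and (C) holds. By Lemma 2.2 the measures $\mu_i=e_i\,\mathrm{vol}_Y$ have mass $\kappa_\alpha(P)$. We pass to a subsequence with $\mu_i\to\mu$.

### 5.1 The Singular Set

By monotonicity, $\theta(y)=\lim_{s\to0}s^{-1}\mu(B_s(y))$ exists, is upper semicontinuous, and is at most $C\kappa_\alpha(P)$. Put
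$$
S=\{y:\theta(y)\ge\delta_0\}.
$$
This set is closed, and a covering argument gives $\mathcal H^1(S)\le C\kappa_\alpha(P)$.

Near each point outside $S$, Proposition 3.3 supplies the hypotheses of Proposition 3.1 for large $i$. The limiting fibres lie in $\mathcal N$ by Lemma 3.2. Lemma 2.1 and a diagonal argument then prove part (a).

On $Y\setminus S$ we have $e_i\to|du|^2$. Hence $\mu=|du|^2\mathrm{vol}_Y+\nu$, with $\nu$ supported on $S$. The first summand has $1$-dimensional density zero at $\mathcal H^1$-almost every point. Therefore
$$
\nu=\vartheta\,\mathcal H^1|_S,\qquad\vartheta=\theta/2 .
$$
The density of $\nu$ exists and is positive and finite $\nu$-almost everywhere, so $S$ is rectifiable by Preiss's theorem [P87].

If $S=\varnothing$, the convergence is smooth on all of $Y\times X$. Then $P\cong P_u$, and Theorem 1.1(c) applies.

### 5.2 Quantization

The energy controls only $\epsilon G$. To bound the homology classes carried by $S$, we need an estimate for $G$ itself. Write $g_i(y)=\|G(A_i)\|_{L^2(X_y)}$.

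**Lemma 5.1.** *For every smooth function $0\le\zeta\le1$ on $Y$,*
$$
\limsup_{i\to\infty}\int_Y\zeta g_i\le C\mu(\operatorname{supp}\zeta).
$$

*Proof.* We drop the index $i$. Let $Z$ be the set of points where the hypothesis of Lemma 3.2 fails, and let $Z'$ be its $10\epsilon$-neighbourhood. Let $m$ be the integral of $e$ over the $100\epsilon$-neighbourhood of $\operatorname{supp}\zeta$.

By Vitali's covering lemma, $Z'\cap\operatorname{supp}\zeta$ has volume at most $C\epsilon^2m$. Since $g\le\epsilon^{-1}e^{1/2}$, the Cauchy–Schwarz inequality gives $\int_{Z'\cap\operatorname{supp}\zeta}g\le Cm$.

Outside $Z$, the relations (3.2), (3.6) and (3.9) give
$$
\epsilon^2\Delta g\ge C^{-1}g-C\epsilon^{-3}\int_{B_\epsilon(y)}e ,
$$
where the term $\epsilon^2G*G$ has been absorbed. Choose a cutoff $\chi$ that vanishes near $Z$, equals $1$ outside $Z'$, and satisfies $|\nabla^l\chi|\le C\epsilon^{-l}$. Multiply the inequality by $\zeta\chi$ and integrate by parts.

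The terms involving derivatives of $\chi$ are supported in $Z'$, and so are $O(m)$. The term $\epsilon^2\int g\,|\Delta\zeta|$ is $O(\epsilon)$. Hence $\int\zeta\chi g\le Cm+o(1)$, which proves the lemma. ∎

*Proof of Theorem 1.3(b) and (c).* Let $\eta$ be a harmonic $2$-form on $X$. On each fibre $\|V\|^2_{L^2}=\kappa(P_X)+\epsilon^4g^2$. It follows that $|j_i(\eta)|\le C|\eta|(e_i+g_i)$.

By Lemma 5.1, after passing to a subsequence, $j_i(\eta)$ converges to a closed measure-valued $2$-form $J(\eta)$ with $|J(\eta)|\le C|\eta|\,\mu$. Outside $S$ we have $J(\eta)=u^*j_{\mathcal N}(\eta)$, where $j_{\mathcal N}(\eta)$ is the closed $2$-form on $\mathcal N$ defined by the universal connection.

***Step 1 (Direction).*** At $\nu$-almost every $y$, the blow-ups of $\mu$ converge to $\vartheta(y)\mathcal H^1|_\ell$ for a line $\ell$. The blow-ups of $J(\eta)$ converge to a constant $2$-form times $\mathcal H^1|_\ell$. Choose a unit vector $v$ along $\ell$.

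The limiting form is closed, so it is a multiple of the area form of $\ell^\perp$. Write this multiple as $-\langle\eta,\beta\rangle$. This defines $\beta\in H_2(X;\mathbb R)$, with
$$
|\beta|\le C\vartheta(y)\le C\kappa_\alpha(P).
$$
The blow-up of $Q$ is $v\otimes\omega(\beta)\,\mathcal H^1|_\ell$. By Lemma 2.2, $v\cdot\omega(\beta)=\vartheta(y)$, and $v\cdot R\,\omega(\beta)\le\vartheta(y)$ for all $R\in SO(3)$. Therefore
$$
\omega(\beta)=\vartheta(y)\,v .
$$

***Step 2 (Integrality).*** For small $s$, consider the circles of radius between $s$ and $2s$ that are centred on $\ell$ within distance $s$ of $y$ and lie in planes perpendicular to $\ell$. They fill a solid torus. As $s\to0$, the $\mu$-mass of a neighbourhood of this torus is $o(s)$. By Proposition 3.3, the torus misses $S$, and $s|du|=o(1)$ on it.

So, for each such circle $\gamma$, the loop $u(\gamma)$ bounds a disc of area $o(1)$ in $\mathcal N$. Let $D$ be the flat disc bounded by $\gamma$. Near $\gamma\times X$ we have $A_i\to A_u$ smoothly. We may therefore glue $A_i|_{D\times X}$ to the universal connection over the small disc, with an error tending to zero as $i\to\infty$. This gives a connection on a bundle over $S^2\times X$.

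The class $2r\kappa$ of that bundle is integral. Hence the functional $\eta\mapsto\int_Dj_i(\eta)$ is within $o(1)$ of $\frac1{2r}H_2(X;\mathbb Z)$, where we let $i\to\infty$ and then $s\to0$. By Stokes' theorem, the functionals for different circles differ by $o(1)$. Their average against a smooth weight converges to $-\beta$. Thus $\beta\in\frac1{2r}H_2(X;\mathbb Z)$.

***Step 3 (Conclusion).*** By Steps 1 and 2 only finitely many classes $\beta$ occur. Choose one class from each pair $\pm\beta$, and let $S_\beta$ be the set where it occurs. This proves (b). The energy identity is the equation $\mu(Y)=\kappa_\alpha(P)$.

Where $u$ extends smoothly, the form $J(\eta)-u^*j_{\mathcal N}(\eta)$ is closed. By Step 1 it is dual to $-\sum_\beta\langle\eta,\beta\rangle[S_\beta]$. This proves (c). ∎

**Remark 5.2.** Condition (C) enters only through Lemma 3.2. For an arbitrary bundle, the same argument applies over any open subset of $Y$ on which the fibres with small $\|V^+\|_{L^2}$ stay near a compact subset of $\mathcal N$.

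## 6. Examples

In this section $X$ is a $K3$ surface. We first exhibit bundles satisfying (C), and then prove Theorem 1.4.

### 6.1 Compact Fibre Moduli Spaces

Call a hyperkähler structure *generic* if no nonzero integral class is anti-self-dual. Suppose that the structure is generic and that the obstruction class of $P_X$ has order $r$. A splitting of an ASD connection would produce a nonzero integral ASD class. Since $X$ is simply connected, every ASD connection with this obstruction class is therefore irreducible.

By (2.2) these connections are unobstructed. So their moduli space has dimension
$$
4n=4r\kappa(P_X)-4(r^2-1).
$$
Lowering the charge by $1$ lowers $n$ by $r$. Hence (C) holds whenever $0\le n<r$.

### 6.2 Instantons That Do Not Reduce

Take $r=2$ and $\kappa(P_X)=2$, and let $w_2(P_X)$ be the reduction of the hyperplane class of a quartic surface. Then $n=1$.

On a general quartic, Mukai's theorem [M87] says that $\mathcal N$ is a $K3$ surface. It also says that $\eta\mapsto[j_{\mathcal N}(\eta)]$ is an isomorphism $H^2(X;\mathbb Q)\to H^2(\mathcal N;\mathbb Q)$ that rescales the intersection form.

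Condition (C) fails only on a locally finite union of codimension-$3$ subsets of the period domain. So, by deformation, both statements hold for every marked hyperkähler structure satisfying (C), and the integral lattice of $\mathcal N$ corresponds to a fixed lattice in $H^2(X;\mathbb Q)$.

The Kähler forms of $\mathcal N$ are a fixed multiple of the forms $j_{\mathcal N}(\omega_a)$. Surjectivity of the period map and the Torelli theorem [Hu16] now show that *every generic hyperkähler $K3$ surface occurs as $\mathcal N$ for some generic $X$*.

*Proof of Theorem 1.4.* ***Step 1 (A linear model).*** Let $T^4=\mathbb H/\mathbb Z^4$. Let $I_a$ be left multiplication by the standard imaginary quaternions $e_a$, and put $Y=\mathbb R^3/(\mathbb Z\oplus\mathbb Z\oplus\frac12\mathbb Z)$. The immersion
$$
u_0(y)=\tfrac14+y_1e_1+y_2e_2-2y_3e_3
$$
is a Fueter map. It avoids the $2$-torsion points, so it maps into the smooth part of $T^4/\pm1$.

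For a small $3\times3$ matrix $s$, the frame $v_a=\partial_a+\sum_bs_{ab}\partial_b$ defines a flat structure on $Y$. Its Fueter operator is $\mathfrak F_s(u)=\sum_aI_a\,du(v_a)$.

At $(u_0,0)$ the linearization in $u$ is the flat Dirac operator, whose cokernel consists of the constants $\mathbb H$. The derivatives in $s$ are nonzero multiples of the products $e_ae_b$, and these span $\mathbb H$. Thus $(u,s)\mapsto\mathfrak F_s(u)$ is a submersion at $(u_0,0)$.

***Step 2 (A Fueter map to a $K3$ surface).*** The Kummer construction [D12] gives hyperkähler $K3$ surfaces converging smoothly to $T^4/\pm1$ on compact subsets of its smooth part. After a small deformation we may take them to be generic, so each of them is a moduli space $\mathcal N$ as above.

Choose one of them sufficiently close to the limit. The implicit function theorem gives an immersion $u:Y\to\mathcal N$ and a matrix $s$ with $\mathfrak F_s(u)=0$, at which $\mathfrak F$ is still a submersion.

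***Step 3 (The instanton).*** Apply Theorem 1.1 to $u$, letting the flat structure $s'$ vary near $s$ as in Remark 4.4. The map $(z,s')\mapsto\mathfrak o_0(z,s')$ is a submersion at its zero $(0,s)$, and $\mathfrak o_\epsilon\to\mathfrak o_0$ uniformly. By a degree argument, $\mathfrak o_\epsilon$ has a zero $(z_\epsilon,s_\epsilon)$ for all small $\epsilon$, with $(z_\epsilon,s_\epsilon)\to(0,s)$.

The corresponding $G_2$-instantons converge to $A_u$ in $C^1$. They are therefore irreducible, and their mixed curvature converges to $du$. Since $du$ is injective, $\iota_vF_A\neq0$ for every constant $v\neq0$ once $\epsilon$ is small. ∎
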